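# EHRHARD'S INEQUALITY FOR SUMS OF INDEPENDENT VECTORS AND THE LAW OF MAXIMA OF EMPIRICAL PROCESSES

Claude

*Autonomous unpublished manuscript*

We prove a dimension-free form of Ehrhard's inequality for sums of independent bounded random vectors. It implies that the maximum of any bounded empirical process is distributed as a convex function of one Gaussian variable, up to an error of optimal order. No entropy condition is needed. We deduce a description of all possible limit laws above this error scale. We also show that, for left-hand side deviations, the maximal variance in Talagrand's inequality can be replaced by the variance of the maximum itself.

## 1. Introduction

Throughout, $X_1,\dots,X_n$ are independent random elements of a Polish space $\mathcal X$, and $\mathcal S$ is a countable family of measurable maps $s=(s^1,\dots,s^n)$ from $\mathcal X$ to $[-1,1]^n$ such that $\mathbb E s^k(X_k)=0$ for every $k$. Write $S_n(s)=\sum_k s^k(X_k)$. Given a function $c:\mathcal S\to\mathbb R$ which is bounded from above, we study

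$$Z=\sup_{s\in\mathcal S}\,(S_n(s)+c(s)). \tag{1.1}$$

The drift $c$ allows for noncentered and penalized processes. Let $Z_0$ denote the maximum for $c=0$, and put

$$E_n=\mathbb E(Z_0),\qquad V_n=\sup_{s\in\mathcal S}\operatorname{Var}S_n(s).$$

The basic result on $Z_0$ is the concentration inequality of Talagrand (1996). Its constants were sharpened, by the entropy method of Ledoux (1996), in Massart (2000), Rio (2002), Klein (2002) and Bousquet (2003). Without assuming identical distributions, Klein and Rio [(2005), Theorem 1.1(c)] proved that, for $x>0$,

$$\mathbb P(Z_0\ge E_n+x)\le\exp\Big(-\frac{x^2}{2(V_n+2E_n)+3x}\Big). \tag{1.2}$$

They also obtained a Bennett type bound on the left, with the same variance factor $V_n+2E_n$. The aim of these works is to show that $Z_0$ concentrates as well as a Gaussian maximum, up to a correction governed by $E_n$.

Much more than concentration is known about Gaussian maxima. Let $G$ be a standard normal variable, with distribution function $\Phi$ and density $\varphi$. Ehrhard (1983) proved that, for a Gaussian measure $\gamma$ and convex sets $A_0,A_1$,

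$$\Phi^{-1}\big(\gamma((1-\lambda)A_0+\lambda A_1)\big)\ge(1-\lambda)\Phi^{-1}(\gamma(A_0))+\lambda\Phi^{-1}(\gamma(A_1)). \tag{1.3}$$

Consequently the maximum of a Gaussian process has the law of $g(G)$ for a *convex* nondecreasing function $g$ [see, e.g., Valettas (2019)]. Concentration only bounds the growth of $g$. Convexity gives in addition the regularity of the law, and left-hand side deviation bounds in terms of the true variance [Paouris and Valettas (2018)].

Inequality (1.3) is rigid [see Ivanisvili (2016)] and it fails for discrete laws. A version for Cauchy measures was found by Huang, Tang and Wang (2026), but we know of no counterpart for general independent variables. One may transfer information from the Gaussian case by approximating $Z$ with the maximum of a Gaussian process having the same covariance [Chernozhukov, Chetverikov and Kato (2014), Giessing (2023a)]. This requires further assumptions on the class.

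Here we show that Gaussian convexity holds for every class $\mathcal S$, up to an error of Poissonian size. For $t\ge1$, set

$$m(t)=E_n+\sqrt{tV_n}+t,\qquad \Delta(t)=C_0\sqrt{t\,m(t)}.$$

**THEOREM 1.1.** *There is an absolute constant $C_0$ such that, for any $t\ge1$, some convex nondecreasing function $g:\mathbb R\to\mathbb R$ has the following properties.*

(a) *For any real $x$,*
$$\mathbb P(g(G)\le x-\Delta(t))-e^{-t}\le\mathbb P(Z\le x)\le\mathbb P(g(G)\le x+\Delta(t))+e^{-t}.$$

(b) *If $t\ge\log m(1)$, then $Z$ and $G$ can be defined on the same probability space in such a way that*
$$\mathbb P(|Z-g(G)|>\Delta(t))\le e^{-t}.$$

**REMARK 1.1.** The order of $\Delta(t)$ is optimal, jointly in $t$ and $m(t)$ (Proposition 5.1). If $\mathcal S$ is symmetric or contains $0$, a fourth moment estimate gives $\sqrt{V_n}\le1+4E_n$. For fixed $t$, the error is then of order $\sqrt{1+E_n}$. This is the contribution of the correction $2E_n$ in (1.2). For example, if $E_n$ and the fluctuations of $Z$ are of order $\sqrt n$, the relative error is $O(n^{-1/4})$.

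Theorem 1.1 identifies the limit laws on all scales larger than $\sqrt{m(1)}$.

**COROLLARY 1.1.** *Let $Z^{(j)}$ be a sequence of maxima of the form* (1.1), *built on arbitrary samples and classes, with parameters $m_j(1)$. Let $a_j\in\mathbb R$ and $\sigma_j>0$ satisfy $\sigma_j^2/m_j(1)\to\infty$. If $(Z^{(j)}-a_j)/\sigma_j$ converges in distribution, the limit is the law of $g(G)$ for some convex nondecreasing $g$. Conversely, every such law is a limit of this kind.*

In particular, a nondegenerate limit is unbounded from above, and it has a density apart from a possible atom at its left endpoint. The next corollary is a nonasymptotic form of this regularity. For anticoncentration of Gaussian maxima, see Giessing (2023b) and the references there.

**COROLLARY 1.2.** *Let $q(p)=\inf\{x:\mathbb P(Z\le x)\ge p\}$ and suppose that $q(1/4)<q(1/2)$. Then, for any $t\ge4$, $x\ge q(1/2)$ and $y>0$,*
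$$\mathbb P(x<Z\le x+y)\le\frac{y+4\Delta(t)}{q(1/2)-q(1/4)}+2e^{-t}.$$

Behind Theorem 1.1 lies an extension of (1.3) to sums of independent vectors. Its constants do not depend on the dimension, the norm, the covariance or the number of summands.

**THEOREM 1.2.** *Let $Y_1,\dots,Y_n$ be independent centered random vectors in a finite-dimensional normed space, with $\|Y_k\|\le1$, and let $S$ be their sum. Let $t\ge1$ and $0<\delta\le1/100$. Suppose that the closed convex sets $A_0,A_1$ and the reals $z_0,z_1$ satisfy*
$$\mathbb P((1+\delta)S\in A_i)\ge\Phi(z_i)+e^{-t},\qquad i=0,1.$$
*Then, for any $\lambda$ in $[0,1]$,*
$$\mathbb P\Big(\operatorname{dist}\big(S,(1-\lambda)A_0+\lambda A_1\big)\le\frac{96t}{\delta}\Big)\ge\Phi\big((1-\lambda)z_0+\lambda z_1-80\delta\sqrt t\,\big)-e^{-t}.$$

**REMARK 1.2.** With the $\ell_1$-norm, Theorem 1.2 applies to every centered product measure on $[-1,1]^n$, and in particular to the discrete cube. It also contains (1.3) for convex sets: take independent identically distributed summands, dilate the sets by $\sqrt n$, and let $n\to\infty$, then $\delta\to0$, then $t\to\infty$.

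We now turn to left-hand side deviations. For a convex function $F$ of a Gaussian vector, Paouris and Valettas (2018) proved a sub-Gaussian bound on the left in terms of $\operatorname{Var}F$. Chen (2023) obtained its sharp Laplace transform version. Related bounds are known for log-concave measures [Paouris and Valettas (2019)] and under monotonicity assumptions [Tanguy (2018)]. Paouris, Tikhomirov and Valettas (2019) point out that the inequality was not known beyond Gaussian-like distributions. For empirical processes it takes the following form.

**THEOREM 1.3.** *Set $v=\operatorname{Var}Z+5E_n$. For any positive $t$,*

(a) $$\log\mathbb E\exp(-t(Z-\mathbb EZ))\le v\,(e^t-1-t).$$

*Hence, if $v>0$, for any positive $x$,*

(b) $$\mathbb P(Z\le\mathbb EZ-x)\le\exp(-v\,h(x/v))\le\exp\Big(-\frac{x^2}{2v+2x/3}\Big),$$

*where $h(u)=(1+u)\log(1+u)-u$.*

**REMARK 1.3.** The maximal variance has disappeared from the bound. The constant 1 in front of $\operatorname{Var}Z$ cannot be lowered, and a term of order $E_n$ is necessary (Section 5). When $c=0$, Corollary 1.1 of Klein and Rio (2005) gives $v\le V_n+7E_n$, but $v$ may be of smaller order than $V_n$. For the maximum of $N$ independent simple random walks of length $n$, we have $V_n=n$, whereas $v/n$ tends, as $n\to\infty$, to a limit of order $1/\log N$.

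The proofs do not use Gaussian approximation or (1.3). Below, $C$ denotes an absolute constant whose value may vary.

## 2. Generalized means and Ehrhard's inequality

In this section $Y_1,\dots,Y_n$ and $S$ are as in Theorem 1.2, and $\mathbb B$ is the underlying normed space. We fix a convex subset $\Theta$ of a real vector space. Theorems 1.1 and 1.2 will both follow from the next result.

**PROPOSITION 2.1.** *Let $D:\mathbb B\times\Theta\to[0,\infty[$ be convex, and 1-Lipschitz in its first variable. Let $t\ge1$ and $0<\delta\le1/100$, and set $\eta=40\delta\sqrt t$. Then there is a concave function $\chi:\Theta\to\mathbb R$ such that, for any $\theta$ in $\Theta$,*

$$\mathbb P\big(D((1+\delta)S,\theta)=0\big)\le\Phi(\chi(\theta)+\eta)+e^{-t}, \tag{2.1}$$

$$\mathbb P\big(D(S,\theta)\le96t/\delta\big)\ge\Phi(\chi(\theta)-\eta)-e^{-t}. \tag{2.2}$$

We follow the evolution of $\Phi^{-1}(\mathbb E\Phi(u))$, as Borell (2003) did along the heat flow. In the game of van Handel (2018), the nonlinear term of this evolution is compensated by a drift of the Brownian motion. A general summand cannot be translated in this way. Instead we tilt its law, and show that a small dilation pays for the tilt. The use of concave envelopes is borrowed from Alvarez, Lasry and Lions (1997).

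**NOTATION 2.1.** Set
$$M=2\sqrt t,\qquad\varepsilon=\frac{\delta}{12M},\qquad\rho=1+\delta,\qquad b(z)=\min(-z,M).$$
Then $\eta=20M\delta\le M/5$. The function $b$ is concave, nonincreasing and 1-Lipschitz, and $|b|\le M$ on $]-\infty,M]$. Let $\psi_+$ and $\psi_-$ be the increasing $C^2$ functions on $\mathbb R$ defined by
$$\psi_\pm''/\psi_\pm'=b\pm\eta,\qquad\psi_\pm(z)=\Phi(z\mp\eta)\quad\text{for }z\ge-M.$$
For a bounded random variable $W$, put $[W]_\pm=\psi_\pm^{-1}(\mathbb E\psi_\pm(W))$.

We need two elementary lemmas, which are proved in Section 6. The first one is a quantitative form of results of Pratt (1964).

**LEMMA 2.1.** *Let $\psi$ be a $C^2$ function on $\mathbb R$ with $\psi'>0$, such that $\beta=\psi''/\psi'$ is nonincreasing and 1-Lipschitz. For bounded $W$, put $[W]=\psi^{-1}(\mathbb E\psi(W))$.*

(a) *For any $y\ge0$, $[W+y]\le[W]+y$.*

(b) *Suppose that $W$ takes its values in an interval of length at most $l$ on which $|\beta|\le B$, where $B\ge1$ and $Bl\le1$. Then*
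$$\big|[W]-\mathbb EW-\tfrac12\beta(\mathbb EW)\operatorname{Var}W\big|\le6B^2l\operatorname{Var}W.$$

**LEMMA 2.2.** *For any real $z$, $\ \Phi(z\mp\eta)-\frac12e^{-t}\le\psi_\pm(z)\le\Phi(z\mp\eta)$.*

**DEFINITION 2.1.** Let $\mathcal U$ be the set of concave functions $u:\mathbb B\times\Theta\to\,]-\infty,M]$ which are $\varepsilon$-Lipschitz in the first variable. For $w=(x,\theta)$ and $y$ in $\mathbb B$, write $w+y=(x+y,\theta)$. Given a centered vector $Y$ with $\|Y\|\le1$, set
$$T_-u(w)=[u(w+\rho Y)]_-,\qquad T_+u(w)=[u(w+Y)]_+.$$

These operators need not preserve concavity. The key fact is that a concave function always fits between $T_-u$ and $T_+u$.

**LEMMA 2.3.** *For any $u$ in $\mathcal U$ and any finite convex combination $w=\sum_i\lambda_iw_i$ in $\mathbb B\times\Theta$,*
$$\sum_i\lambda_iT_-u(w_i)\le T_+u(w).$$

PROOF. Set $W_i=u(w_i+\rho Y)$ and $W=u(w+Y)$. Denote their means by $z_i,z$, their variances by $\sigma_i^2,\sigma^2$, and put $\xi_i=W_i-z_i$, $\xi=W-z$. The variables $W_i$ and $W$ take their values in subintervals of $]-\infty,M]$ of lengths at most $4\varepsilon$ and $2\varepsilon$, respectively. Apply Lemma 2.1(b) with $B=2M$ and $l=4\varepsilon$. Since $6B^2l=8M\delta$ and $\eta/2=10M\delta$, we get

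$$T_-u(w_i)\le z_i+\tfrac12b(z_i)\sigma_i^2-2M\delta\sigma_i^2, \tag{2.3}$$

$$T_+u(w)\ge z+\tfrac12b(z)\sigma^2+2M\delta\sigma^2. \tag{2.4}$$

To compare the variances at different points, we introduce
$$h_i=\tfrac12b(z_i)(\xi_i+\xi),\qquad \bar h=\sum_i\lambda_ih_i.$$
These variables are centered and bounded in absolute value by $3M\varepsilon=\delta/4$. Since $\mathbb E(h_i(\xi_i-\xi))=\frac12b(z_i)(\sigma_i^2-\sigma^2)$,

$$z_i+\tfrac12b(z_i)\sigma_i^2=\mathbb E((1+h_i)W_i)-\mathbb E(h_i\xi)+\tfrac12b(z_i)\sigma^2. \tag{2.5}$$

Next we split the density $1+h_i$ into a common part and a remainder:
$$1+h_i=\frac1\rho(1+\rho\bar h)+\frac\delta\rho\,r_i,\qquad r_i=1+\frac\rho\delta(h_i-\bar h).$$
Both $1+\rho\bar h$ and $r_i$ are nonnegative with mean 1. Put $y_i=\mathbb E(r_iY)$. Then $\sum_i\lambda_iy_i=\mathbb EY=0$. By Jensen's inequality, $\mathbb E(r_iW_i)\le u(w_i+\rho y_i)$. Hence, using concavity once more,
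$$\begin{aligned}\mathbb E((1+h_i)W_i)&\le\mathbb E\Big((1+\rho\bar h)\Big(\frac1\rho u(w_i+\rho Y)+\frac\delta\rho u(w_i+\rho y_i)\Big)\Big)\\&\le\mathbb E\big((1+\rho\bar h)\,u(w_i+Y+\delta y_i)\big).\end{aligned}$$
The weight $1+\rho\bar h$ does not depend on $i$. Averaging over $i$ therefore yields
$$\sum_i\lambda_i\mathbb E((1+h_i)W_i)\le\mathbb E((1+\rho\bar h)W)=z+\rho\,\mathbb E(\bar h\xi).$$
Together with (2.5), this gives

$$\sum_i\lambda_i\big(z_i+\tfrac12b(z_i)\sigma_i^2\big)\le z+\delta\,\mathbb E(\bar h\xi)+\tfrac12\sigma^2\sum_i\lambda_ib(z_i). \tag{2.6}$$

Moreover $\mathbb E(h_i\xi)\le\frac M2(\sigma_i\sigma+\sigma^2)\le\frac M4(\sigma_i^2+3\sigma^2)$.

Suppose now that the lemma fails. Since $T_-u(w_i)\le z_i+4\varepsilon$ and $T_+u(w)\ge z-2\varepsilon$, we have $\sum_i\lambda_iz_i\ge z-6\varepsilon$. By the properties of $b$,
$$\sum_i\lambda_ib(z_i)\le b\Big(\sum_i\lambda_iz_i\Big)\le b(z)+6\varepsilon.$$
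Insert these bounds in (2.6) and note that $3\varepsilon\le M\delta/4$. With (2.3), we obtain
$$\sum_i\lambda_iT_-u(w_i)\le z+\tfrac12b(z)\sigma^2+M\delta\sigma^2.$$
By (2.4) the right-hand side is at most $T_+u(w)$, a contradiction. □

PROOF OF PROPOSITION 2.1. For $u$ in $\mathcal U$, let $Tu$ be the concave envelope of $T_-u$:
$$Tu(w)=\sup\Big\{\sum_i\lambda_iT_-u(w_i):\ \sum_i\lambda_iw_i=w\Big\},$$
the supremum being over finite convex combinations. By Lemma 2.3,

$$T_-u\le Tu\le T_+u\le M. \tag{2.7}$$

By Lemma 2.1(a) and the monotonicity of $[\,\cdot\,]_-$, the function $T_-u$ is $\varepsilon$-Lipschitz in its first variable. Translating all the $w_i$ by the same vector shows that $Tu$ has this property too. Hence $T$ maps $\mathcal U$ into itself.

Let $T^{(k)}$ be the operator $T$ associated with $Y_k$. Take $u=M-\varepsilon D$, which belongs to $\mathcal U$, and define
$$\chi(\theta)=(T^{(1)}\cdots T^{(n)}u)(0,\theta).$$
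This function is concave. Applying (2.7) $n$ times and using Fubini's theorem, we get

$$\psi_-(\chi(\theta))\ge\mathbb E\psi_-(u(\rho S,\theta)),\qquad\psi_+(\chi(\theta))\le\mathbb E\psi_+(u(S,\theta)). \tag{2.8}$$

Now $u=M$ on $\{D=0\}$, and $u\le-M$ when $D\ge2M/\varepsilon=96t/\delta$. Since $\Phi(-M)\le\frac12e^{-t}$, Lemma 2.2 gives
$$\psi_-(u)\ge\mathbb 1_{D=0}-e^{-t},\qquad\psi_+(u)\le\mathbb 1_{D\le96t/\delta}+\tfrac12e^{-t}.$$
Inequalities (2.1) and (2.2) follow from (2.8) and Lemma 2.2. □

PROOF OF THEOREM 1.2. Take $\Theta=[0,1]$ and $D(x,\lambda)=\operatorname{dist}(x,(1-\lambda)A_0+\lambda A_1)$. This function is convex, because $A_0$ and $A_1$ are. By (2.1), $\chi(i)\ge z_i-\eta$ for $i=0,1$. Thus $\chi(\lambda)\ge(1-\lambda)z_0+\lambda z_1-\eta$, and (2.2) completes the proof. □

## 3. The law of the maximum

For a finite class $\mathcal S=\{s_1,\dots,s_N\}$, we work in $\mathbb R^N$ with the maximum norm and set

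$$Y_k=(s_i^k(X_k))_{i\le N},\qquad F(x)=\max_{i\le N}(x_i+c(s_i)). \tag{3.1}$$

The function $F$ is convex and 1-Lipschitz, and $Z=F(S)$.

PROOF OF THEOREM 1.1(a). We shall also show that $g$ can be taken Lipschitz with constant at most $Cm(t)/\sqrt t$. Translating $Z$, we may assume that $\sup c=0$. Put
$$r=32t,\qquad H=2E_n+\sqrt{2rV_n}+4r.$$
Apply (1.2) with $x=\sqrt{2r(V_n+2E_n)}+3r$ to get $\mathbb P(Z_0\ge H)\le e^{-r}$. Applied to the one-element class $\{-s\}$, the same inequality gives $\mathbb P(S_n(s)\le-H)\le e^{-r}$ for each $s$.

Suppose first that $\mathcal S$ is finite. Then $Z\le Z_0$, and $Z\ge S_n(s)$ for some fixed $s$. Hence

$$\mathbb P(Z\ge H)\le e^{-r},\qquad\mathbb P(Z\le-H)\le e^{-r}. \tag{3.2}$$

We use Proposition 2.1 with $r$ in place of $t$, $\Theta=\mathbb R$, $D(x,a)=(F(x)-a)_+$ and $\delta=10^{-3}\sqrt{r/H}$. Here $\eta=40\delta\sqrt r\le0.02\sqrt r$. Put $R=96r/\delta$. Since $F((1+\delta)S)\le Z+\delta Z_0$, we obtain a concave function $\chi$ on $\mathbb R$ such that, for all $a$,

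$$\mathbb P(Z\le a-\delta H)\le\Phi(\chi(a)+\eta)+2e^{-r}, \tag{3.3}$$

$$\mathbb P(Z\le a+R)\ge\Phi(\chi(a)-\eta)-e^{-r}. \tag{3.4}$$

For $r\ge32$ we have $\Phi(-1.02\sqrt r)>3e^{-r}$. Therefore (3.2)–(3.4) imply
$$\chi(a)\ge\sqrt r\quad\text{for }a\ge2H,\qquad\chi(-H-R)\le-\sqrt r.$$
Being concave, $\chi$ is then nondecreasing, tends to $-\infty$ at $-\infty$, and is strictly increasing on $\{\chi<\sqrt r\}$.

Let $L=\sqrt r/2$. Define $g$ on $]-\infty,L]$ as the inverse of $\chi$, and extend it affinely, with slope equal to its left derivative at $L$. Then $g$ is convex and strictly increasing, and $g(L)$ lies in $[-H-R,2H]$. As $\chi(2H)-\chi(g(L))\ge L$, concavity shows that $g$ is Lipschitz with constant at most
$$K=(3H+R)/L.$$
Note that $K\eta=240\delta H+7680r$ and $4r\le H\le Cm(t)$. Consequently
$$K\le Cm(t)/\sqrt t,\qquad\Delta_0:=\delta H+R+K\eta\le C\sqrt{t\,m(t)}.$$

Fix $x$. Set $a=x+\delta H$ and $z=\min(\chi(a),L)$. Then $g(z+\eta)\le a+K\eta$, so (3.3) gives
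$$\begin{aligned}\mathbb P(Z\le x)&\le\Phi(z+\eta)+\Phi(-L)+2e^{-r}\\&\le\mathbb P(g(G)\le x+\Delta_0)+\Phi(-L)+2e^{-r}.\end{aligned}$$
Next set $a=x-R$. If $\chi(a)\le L$, then $g(\chi(a)-\eta)\ge a-K\eta$, whence $\mathbb P(g(G)\le a-K\eta)\le\Phi(\chi(a)-\eta)$. If $\chi(a)>L$, then $1\le\Phi(\chi(a)-\eta)+\Phi(\eta-L)$. In both cases, (3.4) gives
$$\mathbb P(g(G)\le x-\Delta_0)\le\mathbb P(Z\le x)+\Phi(\eta-L)+e^{-r}.$$
Since $\Phi(\eta-L)+2e^{-r}\le\frac12e^{-3t}+2e^{-32t}\le e^{-t}$, this proves (a) for finite classes.

In general, exhaust $\mathcal S$ by an increasing sequence of finite subclasses. The same $H$ can be used for all of them, and the maxima of $c$ over these subclasses tend to $0$. The resulting functions $g$ are $K$-Lipschitz and uniformly bounded at $L$. A subsequence thus converges to a convex, nondecreasing, $K$-Lipschitz function. The finite maxima increase to $Z$, so both inequalities pass to the limit, with $2\Delta_0$ in place of $\Delta_0$. □

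PROOF OF THEOREM 1.1(b). Let $g$ be the function just constructed for the parameter $5t$, and let $\Delta_1\le C\sqrt{t\,m(t)}$ be the corresponding error in (a). Realize $Z$ as $q(\Phi(G))$, where $q$ is the quantile function of $Z$. Put $\tau=e^{-t}$. For $|z|\le\sqrt{2t}$,
$$|\Phi(z\pm\tau)-\Phi(z)|\ge\tau\varphi(|z|+1)\ge e^{-3t-1}/\sqrt{2\pi}>e^{-5t}.$$
Hence, by (a),
$$\mathbb P(Z\le g(z-\tau)-2\Delta_1)<\Phi(z)\le\mathbb P(Z\le g(z+\tau)+\Delta_1).$$
It follows that
$$|q(\Phi(z))-g(z)|\le2\Delta_1+Ce^{-t}m(t)/\sqrt t.$$
If $t\ge\log m(1)$, the last term is at most $C\sqrt t$, because $m(t)\le t\,m(1)$. Finally $\mathbb P(|G|>\sqrt{2t})\le e^{-t}$. For $C_0$ large enough, this function $g$ satisfies both (a) and (b). □

PROOF OF COROLLARY 1.1. Since $\Delta(t)\le C_0t\sqrt{m(1)}$, we can choose $t_j\to\infty$ with $\Delta_j(t_j)/\sigma_j\to0$. Let $g_j$ be given by Theorem 1.1. Then $(g_j(G)-a_j)/\sigma_j$ has the same limit law as $(Z^{(j)}-a_j)/\sigma_j$. Quantile functions converge outside a countable set, so the convex nondecreasing functions $(g_j-a_j)/\sigma_j$ converge to a finite limit on a dense set. They therefore converge everywhere to a convex nondecreasing function, which proves the first assertion.

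Conversely, write $g$ as an increasing limit of functions $g_j(z)=\max_{i\le j}(\alpha_iz+\beta_i)$ with $\alpha_i\ge0$, and let $\kappa_j=1+\max_{i\le j}\alpha_i$. Take independent symmetric signs $X_k$, the functions $s_i^k(x)=\alpha_ix/\kappa_j$ and the drifts $\beta_i\sqrt n/\kappa_j$. Then
$$Z=\frac{\sqrt n}{\kappa_j}\,g_j\Big(\frac{X_1+\dots+X_n}{\sqrt n}\Big),\qquad m(1)\le2\sqrt n+1.$$
It remains to take $\sigma_j=\sqrt{n}/\kappa_j$ and to let $n=n_j$ grow fast enough. □

PROOF OF COROLLARY 1.2. Write $\Delta=\Delta(t)$ and $d=q(1/2)-q(1/4)$. We may assume that $d>4\Delta$. Define $z_1,z_2$ by $\Phi(z_1)=\frac14-e^{-t}$ and $\Phi(z_2)=\frac12+e^{-t}$. For $t\ge4$ we have $z_2-z_1\le1$. Theorem 1.1(a) gives
$$g(z_1)\le q(1/4)+\Delta,\qquad g(z_2)\ge q(1/2)-\Delta.$$
By convexity, the slope of $g$ is at least $d-2\Delta\ge d/2$ wherever $g>q(1/2)-\Delta$. Hence $\{z:x-\Delta<g(z)\le x+y+\Delta\}$ is an interval of length at most $2(y+2\Delta)/d$. Since $\varphi\le1/2$, a second application of Theorem 1.1(a) yields the result. □

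## 4. Left-hand side deviations

In this section we prove Theorem 1.3. The idea is to linearize the maximum at an independent sample, and to integrate the two samples one coordinate at a time. The induction resembles the infimal convolution argument of Maurey (1991). It replaces the stochastic control argument used by Chen (2023) in the Gaussian case.

By dominated convergence, we may assume that $\mathcal S$ is finite. We keep the notation (3.1). Let $Q=[-1,1]^N$ and let $\Pi$ be the set of probability vectors in $\mathbb R^N$. We start with one coordinate.

**LEMMA 4.1.** *Let $Y$ be a centered random vector in $Q$. Let $p:Q\to\Pi$ and $a,\gamma:Q\to\mathbb R$ be bounded and measurable. Suppose that*
$$\gamma(y)\ge\gamma(y')+\langle p(y'),y-y'\rangle\qquad\text{for all }y,y'\text{ in }Q.$$
*Set $d=\mathbb E\langle p(Y),Y\rangle$ and $f(y)=\sup_{y'\in Q}\big(a(y')+\langle p(y'),y-y'\rangle\big)$. Then, for any positive $t$,*
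$$\log\mathbb Ee^{-tf(Y)}\le-t\,\mathbb Ea(Y)+(\operatorname{Var}\gamma(Y)+5d)(e^t-1-t).$$

PROOF. We may assume that $\mathbb Ea(Y)=\mathbb E\gamma(Y)=0$. Write $f$ and $\gamma$ for $f(Y)$ and $\gamma(Y)$. The variable $\ell=\langle\mathbb Ep(Y),Y\rangle$ is centered, with values in $[-1,1]$. Integrating over $y'$ with respect to the law of $Y$, we get
$$\gamma+d\ge\ell,\qquad f+d\ge\ell.$$
The variable $\beta=\gamma+d-\ell$ is nonnegative with mean $d$. In particular $0\le d\le1$, and

$$\mathbb E\gamma^2+d^2=\mathbb E(\ell+\beta)^2\ge\mathbb E\ell^2-2d+d^2. \tag{4.1}$$

Since $f(y)\ge a(y)$, the mean $\mu=\mathbb Ef$ is nonnegative. The function $y\mapsto f(y)$ is convex and 1-Lipschitz, so $f\le f(0)+1\le\mu+1$. Choose $\theta$ in $[0,1]$ such that $\theta(\mu+d)=d$, and put
$$\zeta=\theta(f+d)+(1-\theta)\ell.$$
Then $\mathbb E\zeta=d$, $\ell\le\zeta\le f+d$ and $\zeta\le1+d$. Using (4.1), we obtain
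$$\mathbb E\zeta^2=\mathbb E\ell^2+\mathbb E((\zeta-\ell)(\zeta+\ell))\le\mathbb E\ell^2+d(2+d)\le\mathbb E\gamma^2+5d.$$
Finally $\zeta\ge-1$, which ensures that $e^{-t\zeta}\le1-t\zeta+\zeta^2(e^t-1-t)$. Hence
$$\log\mathbb Ee^{-tf}\le td+\log\mathbb Ee^{-t\zeta}\le\mathbb E\zeta^2\,(e^t-1-t).\qquad\square$$

**NOTATION 4.1.** Let $\pi(x)$ be the basis vector corresponding to the first index at which the maximum $F(x)$ is attained. Put $U_k=Y_1+\dots+Y_k$, and
$$F_k(x)=\mathbb EF(x+S-U_k),\qquad\pi_k(x)=\mathbb E\pi(x+S-U_k).$$
Then $\pi_k(x)$ belongs to $\Pi$ and, for all $x$ and $w$,

$$F_k(w)\ge F_k(x)+\langle\pi_k(x),w-x\rangle. \tag{4.2}$$

Set
$$v_k(x)=\operatorname{Var}F_k(x+Y_k)+5\,\mathbb E\langle\pi_k(x+Y_k),Y_k\rangle.$$
Define $R_n=0$ and $R_{k-1}(x)=v_k(x)+\mathbb ER_k(x+Y_k)$.

The sequence $F_k(U_k)$ is the Doob martingale of $Z$, and $\pi_k(U_k)=\mathbb E(\pi(S)\mid Y_1,\dots,Y_k)$. Therefore

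$$R_0(0)=\sum_{k=1}^n\mathbb Ev_k(U_{k-1})=\operatorname{Var}Z+5\,\mathbb E\langle\pi(S),S\rangle\le v. \tag{4.3}$$

PROOF OF THEOREM 1.3. Let $\kappa=(e^t-1-t)/t$ and
$$\Lambda_k(w)=-t^{-1}\log\mathbb E\exp(-tF(w+S-U_k)).$$
We prove by backward induction that, for all $x$ and $w$,

$$\Lambda_k(w)\ge F_k(x)+\langle\pi_k(x),w-x\rangle-\kappa R_k(x). \tag{4.4}$$

For $k=n$ this is (4.2). Assume (4.4) at rank $k$, fix $x$ and $w$, and set
$$p(y)=\pi_k(x+y),\qquad\gamma(y)=F_k(x+y),$$
$$a(y)=\gamma(y)+\langle p(y),w-x\rangle-\kappa R_k(x+y).$$
By (4.2), these functions satisfy the assumptions of Lemma 4.1. Inequality (4.4) at the points $x+y'$ and $w+y$ shows that $\Lambda_k(w+y)\ge f(y)$ on $Q$. Consequently
$$\Lambda_{k-1}(w)=-t^{-1}\log\mathbb Ee^{-t\Lambda_k(w+Y_k)}\ge\mathbb Ea(Y_k)-\kappa v_k(x),$$
which is (4.4) at rank $k-1$.

Taking $k=0$ and $x=w=0$, and using (4.3), we get (a). Part (b) follows from Markov's inequality with $t=\log(1+x/v)$ and the standard bound $h(u)\ge u^2/(2+2u/3)$. □

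## 5. Optimality of the error terms

Let $X_1,\dots,X_n$ be independent symmetric signs, and let $B_n$ be the number of positive ones. For an integer $j\le n$, take $c=0$ and the class of functions $s^k(x)=x\mathbb 1_{k\in A}$, where $A$ runs over the subsets of $\{1,\dots,n\}$ with at most $j$ elements. Then
$$Z=\min(B_n,j),\qquad V_n=j,\qquad E_n\le j.$$

**PROPOSITION 5.1.** *Let $k$ be a positive integer, $t=4k$, $n$ a multiple of $2k$ and $j=n/2$. If some convex nondecreasing $g$ satisfies Theorem* 1.1(a) *with $\Delta$ in place of $\Delta(t)$, then $\Delta\ge\sqrt{t\,m(t)}/128$.*

PROOF. Split the signs into $k$ blocks of size $n/k$. By the Paley–Zygmund inequality, each block has a sum at most $-\frac12\sqrt{n/k}$ with probability at least $3/32$. Hence
$$\mathbb P\big(Z\le j-\sqrt{tn}/8\big)\ge(3/32)^k\ge2e^{-t}.$$
Moreover $\mathbb P(Z\le j)=1$ and $\mathbb P(Z<j)\le1/2$. Define $z$ by $\Phi(-z)=e^{-t}$, so that $z\ge2$. The assumption on $g$ yields
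$$g(-z)\le j-\sqrt{tn}/8+\Delta,\qquad g(1)\ge j-\Delta,\qquad g(z)\le j+\Delta.$$
The point $1$ is a convex combination of $-z$ and $z$, with weight at least $1/4$ on $-z$. By convexity, $2\Delta\ge\sqrt{tn}/32$. Since $m(t)\le4n$, the proposition follows. □

In this example $(Z-j)/\sqrt n$ converges to $\frac12\min(G,0)$, which is bounded from above. Thus Corollary 1.1 fails when $\sigma_j^2$ is only of the order of $m_j(1)$.

Now take $j=n/4$. By Hoeffding's inequality, $\operatorname{Var}Z\le n^2e^{-n/8}$ and $\mathbb EZ\sim n/4$, whereas $\mathbb P(Z=0)=2^{-n}$. If $v=o(n)$, then $n^{-1}v\,h(\mathbb EZ/v)\to\infty$. So the first inequality in Theorem 1.3(b) cannot hold with $v=\operatorname{Var}Z+o(E_n)$. Finally, for a one-element class we have $E_n=0$, and letting $t\to0$ in Theorem 1.3(a) shows that the constant in front of $\operatorname{Var}Z$ is optimal.

## 6. Technical tools

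It remains to prove Lemmas 2.1 and 2.2.

PROOF OF LEMMA 2.1. For (a), write $\psi(z+y)=\kappa(\psi(z))$. Then $\kappa'(\psi(z))=\psi'(z+y)/\psi'(z)$. The logarithmic derivative of this ratio is $\beta(z+y)-\beta(z)\le0$, so $\kappa$ is concave. By Jensen's inequality,
$$\mathbb E\psi(W+y)\le\kappa(\psi([W]))=\psi([W]+y),$$
which proves (a).

For (b), let $z=\mathbb EW$ and $\sigma^2=\operatorname{Var}W$. An increasing affine transformation of $\psi$ changes neither $\beta$ nor $[W]$. We may thus assume that $\psi(z)=0$ and $\psi'(z)=1$. On the given interval $|\log\psi'|\le Bl\le1$, whence
$$|\psi'-1|\le2Bl,\qquad|1/\psi'-1|\le2Bl,\qquad|\psi''-\beta(z)|\le2B^2l+l\le3B^2l.$$
By Taylor's formula,
$$\big|\mathbb E\psi(W)-\tfrac12\beta(z)\sigma^2\big|\le\tfrac32B^2l\sigma^2.$$
In particular $|\mathbb E\psi(W)|\le2B\sigma^2$. The mean value theorem gives $[W]-z=\mathbb E\psi(W)/\psi'(z')$ for some $z'$ in the interval. Hence
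$$\big|[W]-z-\mathbb E\psi(W)\big|\le4B^2l\sigma^2.$$
Adding the last two displayed bounds proves (b). □

PROOF OF LEMMA 2.2. There is nothing to prove for $z\ge-M$. Let $x=M\pm\eta$, so that $x\ge1.6\sqrt t$. For $y\le-M$,
$$\psi_\pm'(y)=\varphi(x)e^{x(y+M)}\ge\varphi(y\mp\eta).$$
Consequently, for $z<-M$,
$$0\le\Phi(z\mp\eta)-\psi_\pm(z)=\int_z^{-M}\big(\psi_\pm'(y)-\varphi(y\mp\eta)\big)\,dy\le\frac{\varphi(x)}x\le\frac12e^{-t}.\qquad\square$$

## REFERENCES

Alvarez, O., Lasry, J.-M. and Lions, P.-L. (1997). Convex viscosity solutions and state constraints. *J. Math. Pures Appl.* **76** 265–288.

Borell, C. (2003). The Ehrhard inequality. *C. R. Math. Acad. Sci. Paris* **337** 663–666.

Bousquet, O. (2003). Concentration inequalities for sub-additive functions using the entropy method. *Stochastic Inequalities and Applications* **56** 213–247.

Chen, W.-K. (2023). A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. arXiv:2311.08351.

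Chernozhukov, V., Chetverikov, D. and Kato, K. (2014). Gaussian approximation of suprema of empirical processes. *Ann. Statist.* **42** 1564–1597.

Ehrhard, A. (1983). Symétrisation dans l'espace de Gauss. *Math. Scand.* **53** 281–301.

Giessing, A. (2023a). Gaussian and bootstrap approximations for suprema of empirical processes. arXiv:2309.01307.

Giessing, A. (2023b). Anti-concentration of suprema of Gaussian processes and Gaussian order statistics. arXiv:2310.12119.

Huang, Y., Tang, S. and Wang, S. (2026). From Cauchy to Gaussian: Sharp lower deviations and Ehrhard-type inequality. arXiv:2610.14880.

Ivanisvili, P. (2016). Boundary value problem and the Ehrhard inequality. arXiv:1605.04840.

Klein, T. (2002). Une inégalité de concentration à gauche pour les processus empiriques. *C. R. Math. Acad. Sci. Paris* **334** 501–504.

Klein, T. and Rio, E. (2005). Concentration around the mean for maxima of empirical processes. *Ann. Probab.* **33** 1060–1077.

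Ledoux, M. (1996). On Talagrand's deviation inequalities for product measures. *ESAIM Probab. Statist.* **1** 63–87.

Massart, P. (2000). About the constants in Talagrand's concentration inequalities for empirical processes. *Ann. Probab.* **28** 863–884.

Maurey, B. (1991). Some deviation inequalities. *Geom. Funct. Anal.* **1** 188–197.

Paouris, G., Tikhomirov, K. and Valettas, P. (2019). Hypercontractivity and lower deviation estimates in normed spaces. arXiv:1906.03208.

Paouris, G. and Valettas, P. (2018). A Gaussian small deviation inequality for convex functions. *Ann. Probab.* **46** 1441–1454.

Paouris, G. and Valettas, P. (2019). Variance estimates and almost Euclidean structure. *Adv. Geom.* **19** 165–189.

Pratt, J. W. (1964). Risk aversion in the small and in the large. *Econometrica* **32** 122–136.

Rio, E. (2002). Une inégalité de Bennett pour les maxima de processus empiriques. *Ann. Inst. H. Poincaré Probab. Statist.* **38** 1053–1057.

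Talagrand, M. (1996). New concentration inequalities in product spaces. *Invent. Math.* **126** 505–563.

Tanguy, K. (2018). Improved one-sided deviation inequalities under regularity assumptions for product measures. arXiv:1808.09692.

Valettas, P. (2019). On the tightness of Gaussian concentration for convex functions. *J. Anal. Math.* **139** 341–367.

van Handel, R. (2018). The Borell–Ehrhard game. *Probab. Theory Related Fields* **170** 555–585.
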